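# Linear connectivity forces a k-connected orientation, in finite and infinite graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite $(12k+20)$-connected graph has a $k$-connected orientation. The previous bounds in this problem of Thomassen were quadratic in $k$, and linear order is best possible. We also prove that every $48k$-connected graph, of any cardinality, has a $k$-connected orientation.

## 1. Introduction

Graphs are simple and paths are finite. A graph is *$k$-connected* if it has more than $k$ vertices and stays connected after deleting any set of fewer than $k$ vertices. For digraphs, replace "connected" by "strongly connected".

Let $f(k)$ be the least integer such that every finite $f(k)$-connected graph has a $k$-connected orientation. Define $f_\infty(k)$ in the same way for graphs of arbitrary cardinality. The complete graph on $2k$ vertices shows that $f_\infty(k)\ge f(k)\ge 2k$.

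### Previous results

Nash-Williams [13] proved that every finite $2k$-edge-connected graph has a $k$-arc-connected orientation. Thomassen [16] conjectured that $f(k)$ is finite and, with Jackson, that $f(k)=2k$.

Robbins' theorem [14] gives $f(1)=2$. Jordán [8] proved $f(2)\le 18$, and Thomassen [17] proved $f(2)=4$. Garamvölgyi, Jordán, Király and Villányi [6] proved $f(k)\le 320k^2$ by packing rigid spanning subgraphs. Bai, Bang-Jensen and Yan [2] recently improved this bound through sharp rigidity packing theorems. Forcing rigidity in dimension $d$ requires connectivity of order $d^2$ (see [6, 11]), and to my knowledge no subquadratic bound on $f$ was known.

For infinite graphs, the edge version was proved by Thomassen [18] with $8k$ in place of $2k$, and recently by Assem, Mahmoud and Miraftab [1] with the optimal $2k$. For the vertex version, Egyed's theorem [4] gives $f_\infty(1)=2$. I know of no earlier proof that $f_\infty(k)$ is finite for any $k\ge2$.

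### New results

**Theorem 1.** *For every $k\ge1$, $f(k)\le 12k+20$.*

**Theorem 2.** *For every $k\ge 1$, $f_\infty(k)\le f(4k-3)$. In particular, $f_\infty(k)\le 48k-16$.*

Thus both functions have linear order. The exact conjecture $f(k)=2k$ is not settled here.

### Methods and credit

The starting point is Stein's work [15] on minimally $k$-connected infinite graphs. There, a structure that a finite graph must contain can escape to infinity. Stein controls this by joining all pairs in a finite boundary set by disjoint paths and then working away from those paths, so that the next small separator cannot split the boundary.

We adapt this device to orientations to prove Theorem 2. Our protecting paths are limits of finite paths, and may themselves run through infinity. The other tool of [15], crossing two small separators and counting corners, appears in Lemma 5.

Theorem 1 needs a further ingredient: we orient edges by the signs of a solution of a linear system. The first such system defines Kalai's hyperconnectivity matroid [9] for points on the moment curve. Its signs are controlled by the squared polynomials that show cyclic polytopes to be neighbourly [5]. This produces large, highly connected blocks. A second system joins the blocks, at a cost of only $2k-1$ equations per block.

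Other borrowed ideas are credited where they are used. The proofs assume only textbook facts, such as Menger's theorem.

### Conventions

Fix $k\ge1$. A vertex set is *small* if it has fewer than $k$ elements. We use two elementary facts.

* For a nonnegative circulation in a finite digraph, every arc of positive value lies on a directed cycle of such arcs.
* If $S$ is a set of fewer than $k$ reals, then $p_S(t)=\prod_{s\in S}(t-s)^2$ has degree at most $2k-2$, vanishes on $S$, and is positive elsewhere.

Graphs in Sections 2–4 are finite.

## 2. Finding blocks

**Lemma 3.** *Every graph $G$ has a spanning subgraph $H$ with an orientation $\vec H$ such that:*

*(a) for every small $T$, each arc of $\vec H-T$ lies on a directed cycle of $\vec H-T$;*

*(b) every vertex set $Z$ spans at most $(2k-1)|Z|$ edges of $G-E(H)$.*

*Proof.* Choose distinct reals $t_v$ for $v\in V(G)$. Consider the real functions $\omega$ on ordered pairs of adjacent vertices that satisfy $\omega(u,v)=-\omega(v,u)$ and
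$$\sum_{v\in N(u)}\omega(u,v)\,t_v^{\,j}=0\qquad(u\in V(G),\ 0\le j\le 2k-2).\tag{1}$$
Take such an $\omega$ with maximal support. Let $E(H)$ be its support, and direct $uv$ from $u$ to $v$ when $\omega(u,v)>0$.

If (b) fails for $Z$, then counting equations gives a nonzero solution $\omega'$ supported on the edges of $G[Z]-E(H)$. Then $\omega+\omega'$ has larger support, a contradiction.

For (a), let $p=p_S$ with $S=\{t_w:w\in T\}$, and put
$$g(u,v)=\omega(u,v)\,p(t_u)\,p(t_v).$$
This function is antisymmetric, and $\sum_v g(u,v)=0$ for every $u$ by (1). So $g$ is a nonnegative circulation on $\vec H$. It is positive exactly on the arcs of $\vec H-T$. ∎

The next lemma is Mader's argument [12], with the order of the subgraph recorded.

**Lemma 4.** *A graph with $n$ vertices and more than $3kn$ edges has a $k$-connected subgraph with more than $14k/3$ vertices.*

*Proof.* Choose a minimal vertex set $Q$ with $q:=|Q|\ge3k$ that spans more than $3k(q-k+1)$ edges. The whole vertex set qualifies, so $Q$ exists.

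From $q^2/2>3k(q-k)$ we get $(q-3k)^2>3k^2$. Hence $q>(3+\sqrt3)k>14k/3$. In particular $q-1\ge 3k$, so by minimality every vertex of $Q$ has more than $3k$ neighbours in $Q$.

Suppose $Q$ does not induce a $k$-connected graph. Then $Q=Q'\cup Q''$ for proper subsets with $|Q'\cap Q''|\le k-1$ and no edge between $Q'\setminus Q''$ and $Q''\setminus Q'$. Both subsets have more than $3k$ vertices. By minimality, $Q$ spans at most
$$3k\bigl(|Q'|+|Q''|-2k+2\bigr)\le3k(q-k+1)$$
edges, a contradiction. ∎

## 3. Joining the blocks

Throughout this section, $s=\lceil14k/3\rceil$ and $G$ is an $s$-connected graph. We are given disjoint vertex sets $Q_1,\dots,Q_m$, each of size at least $s$, called *blocks*.

The first lemma is the element-connectivity reduction of Hind and Oellermann [7]; see also [3].

**Lemma 5.** *$G$ has a spanning forest $F$ such that, for every nonempty proper subset $I$ of $\{1,\dots,m\}$, at least $s$ components of $F$ meet both $\bigcup_{i\in I}Q_i$ and $\bigcup_{i\notin I}Q_i$.*

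*Proof.* For each $i$, add a new vertex, called a *terminal*, adjacent to all of $Q_i$. A *separator* is a set of non-terminals whose deletion leaves two terminals in different components. Initially every separator has size at least $s$.

We claim that any edge $e$ between non-terminals can be deleted or contracted so that this remains true. Suppose not.

Since deletion fails, there is a vertex partition $(A,S,B)$ with $|S|\le s-1$ and no $A$–$B$ edge other than $e$. Since contraction fails, there is a partition $(C,R,D)$ with $|R|\le s$, both ends of $e$ in $R$, and no $C$–$D$ edge. Here $S$ and $R$ contain no terminal, while each of $A,B,C,D$ contains one.

Two opposite corners therefore contain terminals, say $A\cap C$ and $B\cap D$. So both
$$(S\cap C)\cup(S\cap R)\cup(A\cap R)\quad\text{and}\quad(S\cap D)\cup(S\cap R)\cup(B\cap R)$$
are separators. Their sizes sum to $|S|+|R|<2s$, a contradiction.

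Apply the claim until no two non-terminals are adjacent. The contracted edges form a spanning forest $F$ of $G$, whose components correspond to the remaining non-terminals. Given $I$, the non-terminals adjacent both to a terminal indexed in $I$ and to one indexed outside $I$ form a separator. So there are at least $s$ of them. ∎

A *spider* is a tree consisting of a *centre* and at least two *legs*. The legs are nontrivial paths that start at the centre and are otherwise disjoint. Their other ends are the *feet*. The following decomposition is due to Klein and Ravi [10].

**Lemma 6.** *Let $L$ be a set of at least two leaves of a rooted tree whose root is not in $L$. Then the tree contains disjoint spiders whose feet are exactly the vertices of $L$.*

*Proof.* Take a deepest vertex $z$ with at least two descendants in $L$. The paths from $z$ to these descendants form a spider. Delete $z$ and all its descendants. If no vertex of $L$ remains, we are done. If exactly one remains, add its path to $z$ as another leg. Otherwise apply induction. ∎

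For a digraph $D$ on $V(G)$ and a small set $T$, form $D^T$ by adding both arcs between any two vertices of the same block and then deleting $T$. Write $\operatorname{imb}_D(v)=|d_D^+(v)-d_D^-(v)|$.

**Lemma 7.** *$G$ has an orientation $D$ with $\operatorname{imb}_D(v)\le23$ for all $v$ such that, for every small $T$, all the sets $Q_i\setminus T$ lie in one strong component of $D^T$.*

*Proof.* Take $F$ from Lemma 5, and fix a linear order on $V(G)$. A *partial orientation* $O$ is a set of edges of $F$, each given a direction. We regard it as a digraph on $V(G)$. It determines the following objects.

* The *cells* are the vertex sets of the components of $O$, ignoring directions. They partition $V(G)$.
* Two blocks are equivalent if, for every small $T$, their vertices outside $T$ lie in the same strong component of $O^T$. A *cluster* is the union of the blocks in an equivalence class.
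* In each component of $F$ that meets at least two clusters, *mark* the first vertex from each cluster that it meets.
* $F_O$ is the union of the paths in $F$ between distinct marks. An edge of $F_O$ is *open* if it is not in $O$. Let $a_O(v)$ be the number of open edges at $v$.

When $O$ is extended, clusters can only merge. Hence marks can only disappear, and $F_O$ can only shrink.

Call $O$ *good* if it satisfies these two conditions.

**(G1)** For every small $T$, each cell disjoint from $T$ lies in one strong component of $O^T$.

**(G2)** $\operatorname{imb}_O(v)\le\max\{0,\,22-a_O(v)\}$ for every $v$.

The empty partial orientation is good. Take a good $O$ with as many edges as possible.

It suffices to show that $O$ has at most one cluster. Indeed, by Euler's theorem the remaining edges of $G$ can be oriented with imbalance at most $1$ at each vertex, and this then gives $D$. So suppose there are $c\ge2$ clusters. We will extend $O$.

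**Step 1: few cells join different clusters.** For a nonempty set $\mathcal C$ of clusters, let $n_{\mathcal C}(B)$ be the number of its members that meet the cell $B$. We claim that
$$\mu(\mathcal C):=\sum_B\max\{0,\,n_{\mathcal C}(B)-1\}\le(k-1)(|\mathcal C|-1).\tag{2}$$
This is clear if $|\mathcal C|=1$. Otherwise, for some small $T$, the members of $\mathcal C$ (with $T$ deleted) do not all lie in the same strong component of $O^T$. Let $\mathcal C_1$ consist of those in one such component, and let $\mathcal C_2$ be the rest.

By (G1), a cell that meets members of both $\mathcal C_1$ and $\mathcal C_2$ must meet $T$. There are at most $k-1$ such cells. Thus $\mu(\mathcal C)\le\mu(\mathcal C_1)+\mu(\mathcal C_2)+k-1$, and (2) follows by induction.

**Step 2: a flow.** Let $J$ be the number of marks. By Lemma 5, each cluster contains at least $s$ marks, so $J\ge14kc/3$.

Call $v$ *heavy* if $a_O(v)\ge23$, and let $h$ be the number of heavy vertices. The forest $F_O$ has at least $21h$ leaves, all of them marks. So $h\le J/21$.

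Form a forest whose vertices are the cells meeting $F_O$ and whose edges are the open edges. For each mark $x$, attach a new leaf $x^*$ to the cell containing $x$. Each component receives at least two new leaves. By Lemma 6 there are disjoint spiders whose feet are exactly the new leaves.

Let $\sigma(x)$ be the spider with foot $x^*$. It contains the cell of $x$. Distinct marks of one cluster lie in different components of $F$, so they belong to different spiders.

Consider real vectors $(y_x)$, indexed by the marks, that sum to zero over the feet of each spider. Such a vector defines a flow: send $y_x$ units from $x^*$ along its leg to the centre, with negative amounts travelling the other way. For every cell $B$,
$$\text{the net flow out of $B$ along open edges is }\sum_{\text{marks }x\in B}y_x.\tag{3}$$

At each heavy vertex $v$, take the open edges at $v$ that lie in a spider. Partition them into pairs and at most one singleton. For each part, require the net flow into $v$ along that part to be zero. Call these the *pairing equations*.

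Consider a spider with $\ell\ge2$ legs. Suppose it has $h_0$ heavy vertices in its centre and $h_1$ in its other cells. Each of the latter contributes at most one pairing equation.

If $h_0=0$, the permitted flows on this spider form a space of dimension at least $\ell-1-h_1$. If $h_0\ge1$, the centre contributes at most $(\ell+h_0)/2$ equations, so the dimension is at least $\ell/2-1-h_0/2-h_1$. In both cases it is at least $\bigl(\ell-3(h_0+h_1)\bigr)/2$.

Summing over the spiders, the permitted vectors $y$ form a space of dimension at least
$$\frac{J-3h}{2}\ge\frac{3J}{7}\ge2kc.$$
Give the spiders distinct real labels $t_\sigma$. Since $2kc>(2k-1)c$, some nonzero permitted vector $y$ satisfies
$$\sum_{\text{marks }x\in C}y_x\,t_{\sigma(x)}^{\,j}=0\qquad(C\text{ a cluster},\ 0\le j\le2k-2).\tag{4}$$
Let $N$ be the set of open edges with nonzero flow, each directed along its flow. Put $O'=O\cup N$.

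**Step 3: $N$ is nonempty.** Call a mark $x$ *active* if $y_x\ne0$, and let $\mathcal C$ be the set of clusters containing an active mark. By (4) and the Vandermonde determinant, each of these clusters contains at least $2k$ active marks.

Suppose $N=\emptyset$. By (3), a cell with an active mark then has at least two, and they lie in different clusters. Hence $\mu(\mathcal C)$ is at least half the number of active marks. This gives $\mu(\mathcal C)\ge k|\mathcal C|$, contrary to (2).

**Step 4: $O'$ is good.** A heavy vertex has imbalance zero in $O$, and the pairing equations keep it zero in $O'$. If $v$ is not heavy and is incident with $b$ edges of $N$, then
$$\operatorname{imb}_{O'}(v)\le22-a_O(v)+b\le22-a_{O'}(v).$$
This proves (G2).

For each spider $\sigma$ with nonzero flow, let $B_\sigma$ be the union of the cells on its legs of nonzero flow, including the centre. The sets $B_\sigma$ are distinct cells of $O'$. Every other cell of $O'$ is a cell of $O$, so it suffices to check (G1) for the $B_\sigma$.

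Fix a small $T$. Let $S$ be the set of labels $t_\sigma$ for which $B_\sigma$ meets $T$. Then $|S|<k$. Multiply the flow on each spider $\sigma$ by $p_S(t_\sigma)$. The result is the flow defined by
$$y'_x=p_S(t_{\sigma(x)})\,y_x .$$
By (4), the values $y'_x$ sum to zero over each cluster.

Every cell of $O$ touched by this new flow misses $T$, so it lies in one strong component of $O^T$. By (3), the net flow along $N$ out of a strong component $\Gamma$ of $O^T$ is therefore $\sum_{x\in\Gamma}y'_x$. Each cluster, with $T$ deleted, is contained in $\Gamma$ or disjoint from it. Also $y'_x=0$ for marks $x\in T$. Hence this sum is zero.

After contracting the strong components of $O^T$, we thus have a nonnegative circulation on the arcs of $N$ that avoid $T$. It is positive on every arc of $N$ inside a set $B_\sigma$ that misses $T$. The two ends of such an arc therefore lie in one strong component of $(O')^T$. Together with (G1) for $O$, this proves (G1) for $O'$.

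So $O'$ is good and larger than $O$, a contradiction. ∎

## 4. Proof of Theorem 1

Let $G$ be $(12k+20)$-connected, and take $H$ and $\vec H$ from Lemma 3. Choose a maximal family of disjoint sets $Q_1,\dots,Q_m$ such that each $H[Q_i]$ is $k$-connected and $|Q_i|>14k/3$.

By Lemma 4 and Lemma 3(b), every vertex set $Z$ disjoint from all the $Q_i$ satisfies
$$|E(G[Z])|\le 3k|Z|+(2k-1)|Z|=(5k-1)|Z|.\tag{5}$$

Apply Lemma 7 with these blocks to get an orientation $D$. Each in-degree and out-degree of $D$ is at least $\lceil(12k+20-23)/2\rceil=6k-1$.

We claim that $D^T$ is strongly connected for every small $T$. Otherwise $V(G)\setminus T$ splits into nonempty sets $X,Y$ with no arc of $D^T$ from $X$ to $Y$. By Lemma 7, one of these sets, say $Z$, misses all the blocks.

If $Z=X$, count the arcs of $D$ with tail in $Z$. If $Z=Y$, count those with head in $Z$. The other end of each counted arc lies in $Z\cup T$. So (5) gives
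$$(6k-1)|Z|\le |E(G[Z])|+(k-1)|Z|\le(6k-2)|Z|,$$
a contradiction. This proves the claim.

Finally, orient $H$ as in $\vec H$ and all other edges as in $D$. Call the result $D'$, and let $T$ be small. By Lemma 3(a), the ends of each edge of $H-T$ lie in one strong component of $D'-T$. So does each set $Q_i\setminus T$, because $H[Q_i]-T$ is connected.

Every arc of $D^T$ can therefore be replaced by a directed path in $D'-T$. Hence $D'-T$ is strongly connected, and $D'$ is $k$-connected. ∎

## 5. Proof of Theorem 2

Put $\kappa=4k-3$ and $K=f(\kappa)$. Let $G=(V,E)$ be $K$-connected. The finite case is immediate. Until Section 5.4, assume that $G$ is countably infinite.

A *split* is a partition $(X,T,Y)$ of $V$ with $T$ finite (possibly empty) and $X,Y$ nonempty. An edge *crosses* the split if it joins $X$ to $Y$. An arc is *forward* if it goes from $X$ to $Y$. The split is *thin* if only finitely many edges cross it. An edge is *inside* a set $A$ if both its ends are in $A$.

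### 5.1 A limit orientation and protecting arcs

**Lemma 8.** *There are an orientation $D_0$ of $G$ and, for each ordered pair of distinct vertices $u,v$, a set $L_{uv}$ of arcs of $D_0$, with the following properties.*

*(a) Every thin split $(X,T,Y)$ with $u\in X$ and $v\in Y$ has at least $\kappa-|T|$ forward arcs in $L_{uv}$.*

*(b) Let $(X,T,Y)$ be any split, and let $A\supseteq T$ be finite. Suppose that every forward arc of $D_0$ is inside $A$, and that no crossing edge lies on a cycle of $G-A$. Then each $L_{uv}$ has only finitely many crossing arcs.*

*Proof.* Exhaust $V$ by finite sets $B_1\subseteq B_2\subseteq\cdots$ of size greater than $K$. Obtain $G_n$ from $G[B_n]$ by adding a *virtual* edge between any two nonadjacent vertices that are joined in $G$ by a path with interior outside $B_n$.

The graph $G_n$ is $K$-connected, so it has a $\kappa$-connected orientation. In it, choose internally disjoint directed $u$–$v$ paths $P_n^1(u,v),\dots,P_n^\kappa(u,v)$ for all distinct $u,v\in B_n$.

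Pass to a diagonal subsequence along which, for every $e\in E$, the direction of $e$ is eventually constant, and so is the truth of each statement "$e\in P_n^j(u,v)$". Let $D_0$ be the limit orientation. Let $L^j_{uv}$ be the set of its arcs that eventually lie on $P^j_n(u,v)$, and put $L_{uv}=\bigcup_jL^j_{uv}$.

(a) Take $n$ so large that $B_n$ contains $u$, $v$, $T$ and the ends of all crossing edges. Also require that the directions of these edges, and their membership in the paths $P_n^j(u,v)$, have stabilised. Then no virtual edge crosses the split. At least $\kappa-|T|$ of the paths avoid $T$, and each supplies a different forward arc in $L_{uv}$.

(b) Suppose some $L^j_{uv}$ has infinitely many crossing arcs. Choose $|A|+2$ of them that are not inside $A$. All of these go from $Y$ to $X$.

Consider each ordered pair $(e,e')$ of chosen arcs for which $G-A$ has a path from the head of $e$ to the tail of $e'$. Fix such a path and an edge $g(e,e')$ that it traverses from $X$ to $Y$. By hypothesis, this edge is a bridge of $G-A$. So every walk in $G-A$ from the head of $e$ to the tail of $e'$ traverses it from $X$ to $Y$.

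Take $n$ so large that $B_n$ contains $A$ and the ends of all the chosen arcs and edges $g(e,e')$. Also require that their directions and membership in $P=P_n^j(u,v)$ have stabilised.

The chosen arcs lie on $P$. Between consecutive ones there are $|A|+1$ disjoint subpaths. One of them, say from the head of $e$ to the tail of $e'$, misses $A$. Expanding its virtual edges gives a walk in $G-A$, which must traverse $g(e,e')$ from $X$ to $Y$.

Both ends of $g(e,e')$ lie in $B_n$, so it is not part of an expanded virtual edge. It is therefore a forward arc of $P$, and hence of $D_0$. But it is not inside $A$, a contradiction. ∎

For a finite set $A$, call an edge *$A$-spare* if it is not inside $A$ and belongs to no $L_{ab}$ with $a,b\in A$.

A *task* is a tuple $(u,v,T,Z)$, where $T\subseteq V$, $Z\subseteq E$, $|T|+|Z|<\kappa$, and $u,v$ are distinct vertices outside $T$.

**Lemma 9.** *Let $(u,v,T,Z)$ be a task, and let $A\supseteq T\cup\{u,v\}$ be finite. Then $v$ can be reached from $u$ in $G-T$ by steps of the following kinds:*

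1. *along an arc of $L_{uv}\setminus Z$;*
2. *along an arc of $D_0$ that is not inside $A$;*
3. *either way along an $A$-spare edge;*
4. *either way along an edge that lies on a cycle of $G-A$.*

*Proof.* Let $X$ be the set of reachable vertices, and suppose that $v\in Y:=V\setminus(X\cup T)$. Steps of kinds 2 and 4 show that Lemma 8(b) applies to $(X,T,Y)$.

No crossing edge is $A$-spare. So every crossing edge is inside $A$ or belongs to one of the finitely many sets $L_{ab}$ with $a,b\in A$. By Lemma 8(b), the split is thin. By Lemma 8(a), it has a forward arc in $L_{uv}\setminus Z$, contrary to the definition of $X$. ∎

### 5.2 The construction

Enumerate $V=\{v_0,v_1,\dots\}$, and list the tasks so that each occurs infinitely often. Starting with $A_0=\emptyset$, we construct finite sets $A_0\subseteq A_1\subseteq\cdots$ and direct some edges.

At stage $n\ge 0$, let $(u,v,T,Z)$ be the $n$th task. If $T\cup\{u,v\}\not\subseteq A_n$, let $P_n$ be empty and put $A_{n+1}=A_n\cup\{v_n\}$.

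Otherwise, delete all bridges from $G-A_n$ and call the resulting components *pieces*. (Such 2-edge-connected pieces also play a central role in [1].) Any two vertices of a piece are joined in it by two edge-disjoint paths.

Contract the pieces. By Lemma 9, the contracted graph has a $u$–$v$ path that avoids $T$ and uses only steps of kinds 1–3. Whenever this path enters a piece at $x$ and leaves it at $y\neq x$, choose two edge-disjoint $x$–$y$ paths in that piece. Insert the first into the path, and call the second a *return path*. This produces a $u$–$v$ path $P_n$ in $G-T$.

Direct the edges of $P_n$ that are not inside $A_n$ along $P_n$. Direct each return path from $y$ to $x$. An inserted path together with its return path is called a *circuit*. In a circuit, each vertex has equal in-degree and out-degree, both at most $2$.

Let $A_{n+1}$ consist of $A_n$, the vertex $v_n$, and the vertices of $P_n$ and of the return paths.

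The edges directed at stage $n$ are inside $A_{n+1}$ but not inside $A_n$, so no edge is directed twice. Orient all remaining edges as in $D_0$, and call the result $D$. The construction has three properties.

**(C1)** The circuits from all stages are pairwise vertex-disjoint, since those of stage $n$ lie in distinct pieces and within $A_{n+1}\setminus A_n$.

**(C2)** If $P_n$ traverses an edge against its direction in $D$, then that step is along an arc of $L_{uv}\setminus Z$, where $(u,v,T,Z)$ is the $n$th task. Indeed, the edge must be inside $A_n$.

**(C3)** If an edge has different directions in $D$ and $D_0$, then it lies on a circuit or is an $A_j$-spare edge of $P_j$ for some $j$.

### 5.3 The orientation is k-connected

Suppose not. Then some split $(X,T,Y)$ with $|T|<k$ has no forward arc in $D$. Let $i\ge1$ be least such that $A_i$ meets both $X$ and $Y$. Choose $u\in A_i\cap X$ and $v\in A_i\cap Y$.

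Let $Z$ be the set of crossing edges that lie on a circuit or on $P_{i-1}$. We claim that $|Z|\le3|T|$.

In a circuit $W$, equally many arcs enter and leave $X$. Every crossing arc enters $X$, and every arc leaving $X$ has its head in $T$. Thus $W$ has at most $2|T\cap V(W)|$ crossing edges. By (C1), the circuits contribute at most $2|T|$ edges in total.

Now consider $P_{i-1}$, if it is nonempty. Its ends lie in $A_{i-1}$, which misses $X$ or $Y$. Suppose $A_{i-1}$ misses $X$. Every edge of the path with an end in $X$ is then directed along the path in $D$. So each crossing edge is an entry of the path into $X$, and the path can leave $X$ only into $T$. Since the path ends outside $X$, it has at most $|T|$ crossing edges. The case where $A_{i-1}$ misses $Y$ is symmetric. This proves the claim.

We have $|T|+|Z|\le4(k-1)<\kappa$, so $(u,v,T,Z)$ is a task. It is carried out at some stage $n$. The path $P_n$ avoids $T$, so it traverses some edge $e$ from $X$ to $Y$, necessarily against its direction in $D$.

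By (C2), this step is along an arc of $L_{uv}\setminus Z$. So $e$ has different directions in $D$ and $D_0$. As $e$ crosses the split and is not in $Z$, it lies on no circuit. By (C3), it is an $A_j$-spare edge of some $P_j$. Each value of $j$ gives a contradiction:

* If $j\le i-2$, then $e$ is inside $A_{i-1}$, so it does not cross the split.
* If $j=i-1$, then $e\in Z$.
* If $j\ge i$, then $u,v\in A_j$, so no edge of $L_{uv}$ is $A_j$-spare.

This proves Theorem 2 for countable graphs.

### 5.4 Arbitrary cardinality

We use a maximality argument, as Thomassen [18] does for edge-connectivity. Let $G$ be any $K$-connected graph.

Every finite set of at least two vertices lies in a countable set $B$ such that $G[B]$ is $K$-connected. To obtain $B$, add $K$ internally disjoint paths between each pair of vertices, and repeat this countably often. By the cases already proved, $G[B]$ has a $k$-connected orientation.

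Order the $k$-connected orientations of induced subgraphs of $G$ by extension. The union of a chain is again $k$-connected. By Zorn's lemma there is a maximal one, say on $G[U]$.

Suppose $U\ne V$. Choose $B$ as above, containing $k$ vertices of $U$ and a vertex outside $U$. Fix a $k$-connected orientation of $G[B]$. Use it on the edges of $G[B]$ that are not inside $U$, keep the old orientation on $G[U]$, and orient the other edges of $G[U\cup B]$ arbitrarily.

Let $T$ be small. The set $U\setminus T$ is strongly connected, and $(B\cap U)\setminus T$ is nonempty. In the chosen orientation of $G[B]$, each vertex of $B\setminus T$ has directed paths to and from $U$ that avoid $T$. Shortest such paths use no edge inside $U$, so they are still directed.

We have thus extended the orientation to a $k$-connected orientation of $G[U\cup B]$, contrary to maximality. Hence $U=V$. ∎
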